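\documentclass[reqno]{amsart}
\usepackage{amssymb,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}{{\bf Problem}}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\DD}{\mathbb D}
\newcommand{\bD}{{\bf D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\N}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sm}{\mathsf m}

\begin{document}

\title[Contact discontinuities for 3-D jets]{Contact discontinuities for 3-D inviscid compressible jets without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the global existence of steady subsonic jets for the three-dimensional Euler system without any symmetry. The gas leaves a semi-infinite nozzle and is separated from a gas at rest by a contact discontinuity that extends from the lip to infinity. The nozzle may have an arbitrary smooth shape, subject to one open and dense condition, provided that it ends with a sufficiently long circular pipe. We also determine the far field. The jet does not approach a cylinder. It spreads into a sheet whose width grows linearly with the distance and whose thickness decays like the inverse of the distance. The result includes the incompressible jet problem of Helmholtz and Kirchhoff.
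\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A steady inviscid flow in $\mathbb R^3$ with velocity $\bf u$, density $\rho$ and pressure $p$ obeys \emph{the Euler system}
\begin{equation}\label{euler}
\dv(\rho{\bf u})=0,\qquad \dv(\rho{\bf u}\otimes{\bf u}+p\,\mathbb I_3)=0,\qquad \dv(\rho{\bf u}B)=0.
\end{equation}
We take the gas to be polytropic with exponent $\gamma>1$, so that the entropy and the Bernoulli invariant are
\[
S=\frac p{\rho^\gamma},\qquad B=\frac12|{\bf u}|^2+\frac\gamma{\gamma-1}S\rho^{\gamma-1}.
\]

\begin{definition}\label{def}
Let a $C^1$ surface $\Gamma$ split an open set into two parts $\Omega^\pm$. We call $({\bf u},\rho,p)$ a weak solution of \eqref{euler} with a \emph{contact discontinuity} $\Gamma$ if
\begin{itemize}
\item[(i)] it is a classical solution with $\rho>0$ in $\Omega^\pm$, continuous up to $\Gamma$ from each side;
\item[(ii)] the two traces of $\bf u$ are different and tangent to $\Gamma$, and the two traces of $p$ agree.
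\end{itemize}
\end{definition}

The basic example is a jet, in which the gas on one side of $\Gamma$ is at rest. Our goal is to construct three-dimensional subsonic jets of infinite length without a symmetry assumption, and to describe their far field.

Subsonic contact discontinuities are well studied when there are two independent variables. In \cite{Bae}, a flat contact discontinuity in a planar duct was shown to be stable. In \cite{BP1}, Bae and Park constructed planar rotational flows bounded by a gas at rest, and proved that they become parallel at infinity. In \cite{BP2}, they treated axisymmetric flows with swirl; see \cite{BY,Park} for recent extensions. Planar flows in general nozzles were obtained in \cite{CHWX,CDY}. For jets issuing from a nozzle, the classical theory is described in \cite{BZ}. In \cite{ACF1,ACF2,ACF3}, planar and axisymmetric jets were constructed by a variational method; see \cite{CG,Li} for recent work. All of these results concern planar or axisymmetric flows. In \cite{WY}, three-dimensional contact discontinuities were studied in the supersonic regime, where the system is hyperbolic. We know of no earlier global existence theorem for a subsonic jet from a prescribed three-dimensional nozzle without symmetry.

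The difficulty is visible in the linearization at a uniform circular jet. In cylindrical coordinates, the perturbation $\phi$ of the potential and the displacement $h$ of $\Gamma$ satisfy
\[
\partial_{x_1}\phi=0,\qquad \partial_{x_1}h=\partial_r\phi\qquad\text{on }r=1.
\]
For an axisymmetric flow, the first condition makes $\phi$ constant on the boundary. Without symmetry it leaves a function of $\theta$ free. Hence the problem is not elliptic, and an iteration loses derivatives. Moreover, a transverse velocity survives at infinity and $h$ grows linearly, so the cylinder cannot serve as a background state.

In this paper the background is a jet whose elliptic cross-section flattens indefinitely. It is known as a formal slender-jet approximation \cite{Taylor,GS}, and its cross-section follows Dirichlet's ellipse \cite{LH}. We show that a long circular pipe selects this mode, and that an exact solution stays close to it up to infinity. The main task is to obtain estimates that are uniform as the aspect ratio of the ellipse tends to zero. We use norms built from polynomial approximation, because the Dirichlet problem on an ellipse preserves polynomial degree (cf.\ \cite{KS}). Derivatives along the jet destroy this property, and we control them by a weighted estimate of Combes--Thomas type \cite{CT}. The lost derivative is recovered from a decreasing radius of analyticity, an idea from the Cauchy--Kovalevskaya theory \cite{Ov,Chemin}. We also use Alinhac's good unknown \cite{Al}.

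Section \ref{s2} states the problem and the main theorem. In Section \ref{s3} we reformulate the problem around the spreading jet, state its solvability as Theorem \ref{T2}, and deduce the existence part of the main theorem. Section \ref{s4} solves a problem in a cut-off domain containing the nozzle and the lip, and Section \ref{s5} solves a problem in the far field. In Section \ref{s6} we join the two solutions and complete the proofs.

\section{Main Theorems}\label{s2}
Let $\DD$ be the unit disc, with polar coordinates $(r,\theta)$, and let $\mathcal C=\mathbb R\times\DD$. Let $\N$ be the image of $\mathcal C$ under a smooth diffeomorphism that preserves $x_1$ and is the identity for $x_1\ge0$. We assume that all derivatives of this map and of its inverse are bounded. No smallness or symmetry is assumed.

Fix $S_0,B_0>0$. A flow with ${\bf u}=\nabla_{\bf x}\varphi$, $S=S_0$ and $B=B_0$ solves \eqref{euler} if
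\begin{equation}\label{pot}
\dv\big(\varrho(|\nabla_{\bf x}\varphi|^2)\nabla_{\bf x}\varphi\big)=0,\qquad
\rho=\varrho(|{\bf u}|^2):=\Big[\frac{(\gamma-1)(B_0-\frac12|{\bf u}|^2)}{\gamma S_0}\Big]^{\frac1{\gamma-1}}.
\end{equation}
Let $\varphi_\N$ be any uniformly subsonic solution of \eqref{pot} in $\N$ that satisfies the slip condition, has positive mass flux, and has bounded derivatives of all positive orders. Such a flow exists for every mass flux below a critical value, for instance if $\N$ is cylindrical far upstream \cite{DXY}.

Choose units so that the uniform subsonic flow in $\mathcal C$ with the same mass flux has speed and density $1$. Set
\[
d_0=1+2\varrho'(1)>0,\qquad \mathbb A_0=\operatorname{diag}(d_0,1,1),\qquad \kappa_k=\mathfrak j_k/\sqrt{d_0},
\]
where $\mathfrak j_1=1.841\ldots$ and $\mathfrak j_2=3.054\ldots$ are the first positive zeros of the Bessel derivatives $J_1'$ and $J_2'$. The distinct Neumann eigenvalues of $\DD$ begin with $0,\mathfrak j_1^2,\mathfrak j_2^2,(3.831\ldots)^2$. We will use
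\begin{equation}\label{num}
\tfrac35\mathfrak j_2<\mathfrak j_1,\qquad \mathfrak j_2<2\mathfrak j_1<3.83.
\end{equation}

\begin{lemma}\label{Lpipe}
There are $q_1,q_2\in\mathbb C$ such that, up to an additive constant,
\[
\varphi_\N=x_1+\sum_{k=1,2}e^{-\kappa_kx_1}J_k(\mathfrak j_kr)\operatorname{Re}(q_ke^{ik\theta})+O(e^{-2\kappa_1x_1})\quad\text{as }x_1\to+\infty .
\]
The expansion can be differentiated.
\end{lemma}
\begin{proof}
For $x_1>0$, the function $\phi=\varphi_\N-x_1$ solves a uniformly elliptic conormal problem, has bounded gradient, and carries zero flux. The energy identity and Poincar\'e's inequality on cross-sections give $\nabla_{\bf x}\phi=O(e^{-\kappa x_1})$ for some $\kappa>0$, and the same bound follows for higher derivatives. Then $\dv(\mathbb A_0\nabla_{\bf x}\phi)=O(e^{-2\kappa x_1})$, with $\phi_r=0$ on the wall. If $2\kappa$ is not the decay rate of a mode, separation of variables shows that $\phi$ is a constant, plus the modes of rate below $2\kappa$, plus $O(e^{-2\kappa x_1})$. After finitely many repetitions we can take $\kappa=\kappa_1$, and \eqref{num} gives the claim.
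\end{proof}

We now cut the nozzle at $x_1=L$ and set $\N_L=\N\cap\{x_1<L\}$. As in \cite{ACF1,ACF2}, the mass flux is prescribed and the speed on the free boundary is part of the solution.

\begin{problem}\label{P1}
Find a properly embedded $C^1$ image $\overline{\Omega^+}$ of $\overline{\mathcal C}$, a constant $p_0$, and a solution $\varphi\in C^1(\overline{\Omega^+})\cap C^2(\Omega^+)$ of \eqref{pot} such that
\begin{itemize}
\item[(a)] $\Omega^+\cap\{x_1<L\}=\N_L$;
\item[(b)] the flow is uniformly subsonic and has the same mass flux as $\varphi_\N$;
\item[(c)] ${\bf u}\cdot{\bf n}=0$ on $\partial\Omega^+$;
\item[(d)] $p=p_0$ and ${\bf u}\ne{\bf 0}$ on $\Gamma:=\partial\Omega^+\cap\{x_1>L\}$.
\end{itemize}
\end{problem}

Filling the rest of $\{x_1>L\}$ with a uniform gas at rest at pressure $p_0$ gives a weak solution with the contact discontinuity $\Gamma$. Since $\partial\Omega^+$ is $C^1$, the surface $\Gamma$ leaves the lip tangentially.

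Let $\mathcal A(t)$ be the increasing solution of
\begin{equation}\label{A}
(1+\mathcal A^{-4})\Big(\frac{d\mathcal A}{dt}\Big)^2=2,\qquad \mathcal A(1)=1.
\end{equation}
It satisfies $\mathcal A(t)=\sqrt2\,t+O(1)$ as $t\to\infty$. Our main result is the following.

\begin{theorem}\label{T1}
\begin{itemize}
\item[(a)] \emph{(Existence)} If $q_2\ne0$, then Problem \ref{P1} has a solution for every sufficiently large $L$. Both $\partial\Omega^+$ and $\varphi$ are locally $C^{1,1/7}$. Set $\e=C_*|q_2|e^{-\kappa_2L}$, where $C_*>0$ is a constant determined by $d_0$. Then the speed on $\Gamma$ is $1+\lambda$ with $|\lambda|\le\e$, and $|{\bf u}-\nabla_{\bf x}\varphi_\N|\le\e^{1/2}$ in $\N_L$.

\item[(b)] \emph{(Asymptotic state)} There is a point ${\bf x}_*$ with the following property. For $t\ge2$, the section of the jet $\Omega^+\cap\{x_1>L\}$ by the sphere $|{\bf x}-{\bf x}_*|=t/\e$ is the image of the ellipse with semi-axes $\mathcal A(t)$ and $1/\mathcal A(t)$ under a map that changes distances by a factor $1+O(\e^{1/6})$. On this section,
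\[
\Big|{\bf u}-(1+\lambda)\frac{{\bf x}-{\bf x}_*}{|{\bf x}-{\bf x}_*|}\Big|+|p-p_0|\le C\e t^{-1/4}.
\]
As $t\to\infty$, the sections, rescaled to the unit sphere, converge to an analytic arc of length $(2\sqrt2+O(\e^{1/6}))\e$. All constants are independent of $t$ and $L$.

\item[(c)] \emph{(Genericity)} Fix the mass flux. The condition $q_2\ne0$ persists under deformations of the wall that are supported in a fixed compact set and small in $C^3$. If $q_2=0$, there are compactly supported deformations, arbitrarily small in $C^\infty$, for which $q_2\neq0$.
\end{itemize}
\end{theorem}

The proof applies without change to incompressible flow, where $\varrho\equiv1$ and $d_0=1$. The jets are irrotational away from $\Gamma$. We make no claim about uniqueness or about short outlets.

\section{Reformulation of Problem \ref{P1} via a spreading background}\label{s3}
From now on, $q_2\ne0$ and $L$ is large. We translate so that the lip lies in $\{x_1=0\}$ and the pipe is $\{x_1>-L\}$. Points of the reference domains $\N$ and $\mathcal C$ are written $(s,y)$ with $y=(y_1,y_2)$. We put $\partial_i=\partial_{y_i}$, $\partial=(\partial_s,\partial_y)$ and $\Gamma^\pm=\{\pm s>0\}\times\partial\DD$. Fix a smooth nondecreasing function $\chi(s)$ that equals $0$ for $s\le1$ and $1$ for $s\ge2$.

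\subsection{The linearized flow at the lip}
The next lemma is proved in \S\ref{s41}.

\begin{lemma}\label{Llip}
For $k=1,2$ there is a real function $\Phi_k(s,r)$ such that $\phi=\Phi_ke^{ik\theta}$ belongs to $W^{2,7/2}_{\rm loc}(\overline{\mathcal C})$ and solves
\[
\dv(\mathbb A_0\partial\phi)=0\ \text{ in }\mathcal C,\qquad \phi_r=0\ \text{ on }\Gamma^-,\qquad \phi_s=0\ \text{ on }\Gamma^+.
\]
Moreover, $\Phi_k=e^{-\kappa_ks}J_k(\mathfrak j_kr)+O(e^{\kappa_1s})$ as $s\to-\infty$, and $\Phi_k=c_kr^k+O(e^{-s})$ as $s\to+\infty$, with $c_k>0$.
\end{lemma}

Rotate the $y$-plane so that $q_2>0$, and set
\[
\phi^{\rm lin}=\sum_{k=1,2}e^{-\kappa_kL}\Phi_k\operatorname{Re}(q_ke^{ik\theta}),\qquad h^{\rm lin}=\int_0^s\phi^{\rm lin}_r\big|_{r=1}\,ds,\qquad \e=2c_2q_2e^{-\kappa_2L}.
\]
By \eqref{num}, $e^{-\kappa_1L}\le C\e^{3/5}$. Hence there are constants $s_1,s_2$ depending only on $d_0$, and a vector ${\bf d}=O(\e^{3/5})$, such that for $s>0$, up to errors $O(\e^{3/5}e^{-s})$,
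\begin{equation}\label{linfar}
\phi^{\rm lin}=\phi^\infty:={\bf d}\cdot y+\frac\e2(y_1^2-y_2^2),\qquad h^{\rm lin}=(s-s_1){\bf d}\cdot y+\e(s-s_2)\cos2\theta .
\end{equation}
The first mode deflects the jet and the second flattens it.

Let $\beta\le1/400$ be the small constant fixed in Lemma \ref{Lnear}, and set
\[
\ell=\frac1{100\beta}\ln\frac1\e,\qquad\text{so that}\quad e^{-\beta\ell}=\e^{1/100},\quad e^{-\ell/4}\le\e,\quad L\le C\ell .
\]
We write $P\lesssim Q$ for $P\le CQ$, and $P\preceq Q$ for $P\le C\ell^CQ$, with $C$ independent of $L$.

\subsection{The equations away from the lip}
Put $\tau=\e(s-s_2)$ and $t=e^\tau$. A prime now denotes $\partial_\tau=\e^{-1}\partial_s$. Define
\begin{gather*}
a=\frac{\mathcal A(t)}t,\qquad b=\frac1{t\mathcal A(t)},\qquad X_0=(ay_1,by_2),\qquad w_0=X_0',\qquad N=\Big(\frac{y_1}a,\frac{y_2}b\Big),\\
\fs=\frac{b'}b,\qquad \mathbb S=\operatorname{diag}\Big(\frac{a'}a,\fs\Big),\qquad \nabla=(\nabla_1,\nabla_2)=(a^{-1}\partial_1,b^{-1}\partial_2),\qquad \Delta=\nabla\cdot\nabla .
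\end{gather*}
Differentiating \eqref{A} gives $a(a'+a'')=b(b'+b'')=:\fg$. Integrating it shows that $a$ is a positive analytic function of $1/t\in[0,1]$. Thus
\begin{equation}\label{back}
\begin{gathered}
ab=t^{-2},\qquad a'=O(t^{-1}),\qquad \fs=-2+O(t^{-1}),\\
\fg=b^2(\fs+\fs'+\fs^2),\qquad w_0+w_0'=\fg N .
\end{gathered}
\end{equation}
The function $\phi_0=\frac12X_0\cdot w_0-\frac1{2t}\int_0^\tau e^{\tau_1}\fg(\tau_1)\,d\tau_1$ satisfies
\[
\nabla\phi_0=w_0,\qquad \phi_0+\phi_0'-\tfrac12|w_0|^2=\tfrac\fg2(|y|^2-1).
\]

Let $\omega(z)=(1-|z|^2/4,\,z)/(1+|z|^2/4)$ be the stereographic parametrization of the unit sphere. Let $\mathcal R$ be the rotation about the point $s_1{\bf e}_1$ through the angle $|{\bf d}|$ that turns ${\bf e}_1$ toward $(0,{\bf d})$. The unknowns are a number $\lambda$, a scalar function $\Psi$, and an $\mathbb R^2$-valued function $\Xi$. Set
\begin{gather*}
X=X_0+\Xi,\qquad \phi=\phi_0+w_0\cdot\Xi+\Psi,\\
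{\bf X}^{\rm far}=\mathcal R\big((s_2-\e^{-1}){\bf e}_1+\e^{-1}t\,\omega(\e X)\big),\qquad \varphi^{\rm far}=s_2+\e^{-1}(t-1)+\e t\phi .
\end{gather*}
For $s\ge2$, the jet will be the image of ${\bf X}^{\rm far}$, with $\varphi\circ{\bf X}^{\rm far}=(1+\lambda)\varphi^{\rm far}$.

In the coordinates $(s,X)$, the Euclidean metric is $t^2(ds^2+\mathfrak n^{-2}|dX|^2)$, where $\mathfrak n=1+\e^2|X|^2/4$. Let $F_{il}=\delta_{il}+\nabla_l\Xi_i$ and ${\bf v}=\nabla\Psi+\mathbb S\Xi$. Since $\nabla\phi=F^Tw_0+{\bf v}$, the gradient of $\phi$ with respect to $X$ is
\[
w=w_0+F^{-T}{\bf v}.
\]
With $\varpi=\phi+\phi'-w\cdot X'$, the radial and angular components of ${\bf u}/(1+\lambda)$ are $1+\e^2\varpi$ and $\e\mathfrak nw$. By \eqref{back},
\begin{equation}\label{varpi}
\varpi+\tfrac12|w|^2=\tfrac\fg2(|y|^2-1)+\Psi'+\Psi+\fg N\cdot\Xi-\tfrac12|\Xi'|^2+\tfrac12|w-X'|^2.
\end{equation}
Let $\hat\rho=\rho/\varrho((1+\lambda)^2)$, and put
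\[
\mu=\hat\rho\,\mathfrak n^{-2}(1+\e^2\varpi),\qquad {\bf q}=(\operatorname{adj}F)(\hat\rho w-\mu X').
\]
Up to a constant factor, the mass flux pulled back to $(s,y)$ is $(\mu\det F,\ \e\operatorname{diag}(a,b)^{-1}{\bf q})$. So \eqref{pot} becomes $(\mu\det F)'+\nabla\cdot{\bf q}=0$, and the slip condition becomes $N\cdot{\bf q}=0$.

The tangential part of $\bf q$ on the boundary is at our disposal, because it only determines the parametrization of $\Gamma$. Let $\overline f(s,y_1)$ denote the average of $f$ over the chord of $\DD$ on which $y_1$ is fixed. For a small constant $\tau_0$ chosen in Section \ref{s5}, we impose ${\bf q}=\mathcal K\Xi$ on the boundary, where
\[
\mathcal K\Xi=3\varsigma\,\overline{\partial_2\Xi_1}\,\Big(y_2,-\frac bay_1\Big),\qquad \varsigma=\chi\Big(\frac{4\tau}{\tau_0}\Big)\frac t{t+\ell^2}.
\]
Note that $N\cdot\mathcal K\Xi=0$. This choice keeps the two faces of the thin jet from sliding past each other in the parametrization.

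Since $(\nabla\cdot\Xi)'=\nabla\cdot(\Xi'-\mathbb S\Xi)$, the mass equation and the conditions $|{\bf u}|=1+\lambda$ and ${\bf q}=\mathcal K\Xi$ take the form
\begin{equation}\label{far}
\begin{cases}
d_0\Psi_{ss}+\Delta\Psi=f_0'+\nabla\cdot{\bf f}&\text{for }y\in\DD,\\
\Psi'=g-\Psi-\fg N\cdot\Xi,\qquad \Xi'={\bf v}-\mathcal K\Xi-{\bf f}&\text{for }y\in\partial\DD,
\end{cases}
\end{equation}
where
\begin{equation}\label{nonlin}
\begin{aligned}
f_0&=-\det\nabla\Xi-(\mu-1)(\det F-1)-(\mu-1-\e d_0\Psi_s),\qquad {\bf f}={\bf v}-\Xi'-{\bf q},\\
2g&=|\Xi'|^2-|w-X'|^2-(\e\varpi)^2-(\mathfrak n^2-1)|w|^2 .
\end{aligned}
\end{equation}

\subsection{The reformulated problem}
Put $\psi=\e\Psi$ and $U=(\psi,\Xi)$, with $\psi$ defined on $\N$ and $\Xi$ on $\mathcal C$. Let $\chi_-=\chi(s+8)$ and $\varphi_*=\chi_-s+(1-\chi_-)\varphi_\N$, where $\varphi_\N$ is normalized by $\varphi_\N-s\to0$. Define $\bf X$ and $\varphi$ by
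\begin{equation}\label{ansatz}
\begin{aligned}
{\bf X}&=(1-\chi)(s,\,y+\chi_-\Xi)+\chi{\bf X}^{\rm far},\\
\varphi\circ{\bf X}&=(1-\chi)(\varphi_*+\psi)+\chi(1+\lambda)\varphi^{\rm far}.
\end{aligned}
\end{equation}
With ${\bf M}=(\operatorname{adj}\partial{\bf X})\,(\rho{\bf u})\circ{\bf X}$, the physical conditions are
\begin{equation}\label{phys}
\dv{\bf M}=0\ \text{ in }\N,\qquad {\bf M}\cdot{\bf n}=0\ \text{ on }\partial\N,\qquad |{\bf u}|^2\circ{\bf X}=(1+\lambda)^2\ \text{ on }\Gamma^+.
\end{equation}
Let $\tilde\tau=\chi(s/(3\ell))\tau$, and let $\tilde\Delta$ be $\Delta$ with its coefficients evaluated at $\tilde\tau$. With $\chi_0=\chi(4s/\ell)$, we fix the parametrization by
\begin{equation}\label{gauge}
\begin{cases}
\Xi_{ss}+\tilde\Delta\Xi=0\ \text{ in }\mathcal C,\qquad \Xi=0&\text{on }\Gamma^-,\\
\chi_0\,{\bf M}\cdot{\bf e}_\theta=(1-\chi_0)\,\Xi_s\cdot{\bf e}_\theta&\text{on }\Gamma^+\cap\{s\le\ell\},\\
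{\bf q}=\mathcal K\Xi&\text{on }\Gamma^+\cap\{s\ge\ell/2\}.
\end{cases}
\end{equation}
In view of \eqref{phys}, the last two conditions agree where both apply. For $s\ge\ell/2$, the system consists of \eqref{far} and the equation for $\Xi$.

\begin{theorem}\label{T2}
For large $L$, the system \eqref{phys}--\eqref{gauge} has a solution with $U\in W^{2,7/2}_{\rm loc}$ and $|\lambda|\le\e$ such that
\begin{align}
|\chi_-\psi|+|\partial\psi|+|\Xi|+|\partial\Xi|&\preceq\e^{3/5}&&\text{for }s\le2\ell,\label{est1}\\
|\Xi|+|\nabla\Xi|+t^{1/4}\big(|\Psi|+|\Psi_s|+|{\bf v}|+|\Xi'|\big)&\le\e^{1/6}&&\text{for }s\ge2\ell.\label{est2}
\end{align}
\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{T1}(a)}]
The map $\bf X$ is the identity for $s\le-7$ and on the wall, and it preserves $s$ for $s\le1$. For $s\le\e^{-1/2}$ its differential is close to the identity. For $s\ge2$ it sends the section $\{s\}\times\DD$ into the sphere of radius $t/\e$ about ${\bf x}_*=\mathcal R((s_2-\e^{-1}){\bf e}_1)$. It is injective on each such section, because $F$ is close to the identity and the ellipse $X_0(\DD)$ is convex. Hence $\bf X$ is a proper embedding, and $\Omega^+={\bf X}(\N)$ satisfies (a) of Problem \ref{P1}.

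By \eqref{est1}, \eqref{est2} and \eqref{varpi}, the velocity is within $\e^{1/2}$ of $\nabla_{\bf x}\varphi_\N$ in the nozzle, and the speed is close to $1$ in the jet. The construction gives $\partial\psi\in L^2(\N\cap\{s<0\})$, so the mass flux is unchanged. Conditions (c) and (d) follow from \eqref{phys}. Finally, $W^{2,7/2}\subset C^{1,1/7}$, and $\varphi$ is smooth in $\Omega^+$ by elliptic regularity.
\end{proof}

\section{Free boundary problem in a cut-off domain}\label{s4}
\subsection{The linear problem}\label{s41}
Let $\sigma_*>0$ be small. Choose a smooth $\sigma(s)\ge0$ with $|\sigma_s|\lesssim\sigma_*$, such that $\sigma=0$ for $s\le-3$ and $\sigma=\sigma_*e^{-s/\ell}$ for $s\ge-2$. Define
\[
[f]=\sum_{n\ge0}\frac1{n!}\Big(\sum_{i\in\mathbb Z}\big\|e^{-\beta s^+}\sigma^n\partial_\theta^nf\big\|^2_{L^{7/2}(i<s<i+1)}\Big)^{1/2},\qquad [f]_1=[f]+[\partial f].
\]
Vectors are differentiated in cylindrical components; Cartesian components give an equivalent norm. Without the weight $e^{-\beta s^+}$, the norm $[\cdot]_1$ defines a Banach algebra, by Leibniz' rule and $W^{1,7/2}\subset L^\infty$. The weighted space is a module over this algebra. We put
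\[
[U]_{\rm I}=[\chi_-\psi]+[\partial\psi]_1+[\Xi]+[\partial\Xi]_1,\qquad\text{with all norms restricted to }s<3\ell .
\]

Let $\mathbb A$ be the derivative of ${\bf u}\mapsto\varrho(|{\bf u}|^2){\bf u}$ at $\partial\varphi_*$. It is uniformly positive and equals $\mathbb A_0$ for $s\ge-6$. With $\hat\psi=\psi+\lambda s\chi$, consider
\begin{equation}\label{mixed}
\begin{cases}
\dv(\mathbb A\partial\hat\psi-{\bf f})=f&\text{in }\N,\\
(\mathbb A\partial\hat\psi-{\bf f})\cdot{\bf n}=0&\text{on }\partial\N\cap\{s<0\},\\
\hat\psi_s=\lambda+g&\text{on }\Gamma^+.
\end{cases}
\end{equation}
For $d\in\{d_0,1\}$ and a function $g$ with zero trace on $\Gamma^-$, consider also
\begin{equation}\label{dir}
d\,u_{ss}+\Delta_yu=f\ \text{ in }\mathcal C,\qquad u=0\ \text{ on }\Gamma^-,\qquad u_s=g\ \text{ on }\Gamma^+.
\end{equation}

\begin{lemma}\label{Lnear}
Let $\beta$ and $\sigma_*$ be small, independently of $L$, and let the data vanish for $s\ge3\ell$.
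\begin{itemize}
\item[(i)] If $f=0$ for $s\le-L$, then \eqref{mixed} has a solution, depending linearly on the data, with $e^{-\beta s}\psi_s\in H^1(\{s>0\})$ and
\[
|\lambda|+[(\psi,0)]_{\rm I}\preceq[f]+[{\bf f}]_1+[g]_1 .
\]
\item[(ii)] If the data vanish for $s\le-6$, then \eqref{dir} has a unique solution with $e^{-\beta|s|}u_s\in H^1(\mathcal C)$. On $s<3\ell$ it satisfies $[u]+[\partial u]_1\preceq[f]+[g]_1$.
\end{itemize}
\end{lemma}

We use the following known fact \cite{Sh,Da}. Let an $H^1$ function solve $\dv(\mathbb A_0\partial z-{\bf F})=0$, with homogeneous Dirichlet and conormal conditions on the two sides of a smooth curve in a smooth boundary. If ${\bf F}\in L^q$ with $2\le q<4$, then $z\in W^{1,q}$ locally, with the corresponding local estimate.

\begin{proof}
{\bf 1.} First consider \eqref{mixed} in $\mathcal C$ with $\mathbb A=\mathbb A_0$, for data of finite norm that vanish for $s\le-6$. Let ${\bf F}={\bf f}_s+f{\bf e}_1$. We solve
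\[
z=g\ \text{ on }\Gamma^+,\qquad \int_{\mathcal C}(\mathbb A_0\partial z-{\bf F})\cdot\partial\eta=0\quad\text{for all $\eta$ vanishing on }\Gamma^+ .
\]
Poincar\'e's inequality holds on the sections $s>0$. So the Lax--Milgram theorem gives a solution with $e^{-\beta s^+}\partial z\in L^2$ if $\beta$ is small. The local $W^{1,7/2}$ estimate then bounds the term $n=0$ of $[\partial z]$.

The function $\sigma^n\partial_\theta^nz$ solves the same problem with data $\sigma^n\partial_\theta^n({\bf F},g)$, except that
\[
n\sigma_s\sigma^{n-1}\partial_\theta^{n-1}\big(d_0z_\theta\,{\bf e}_1+(d_0z_s-{\bf F}\cdot{\bf e}_1)\,r{\bf e}_\theta\big)
\]
is added to $\sigma^n\partial_\theta^n\bf F$. After division by $n!$ and summation, this term is absorbed if $\sigma_*$ is small. Hence $[\partial z]\lesssim[{\bf F}]+[g]_1$.

For $s\le-6$, separation of variables gives $z=-\lambda+O(e^{\kappa_1s})$ for some constant $\lambda$, which obeys the same bound. Then $\hat\psi=\int_{-\infty}^s(z+\lambda)\,ds$ solves \eqref{mixed}, as one sees by using $\int_s^\infty\eta\,ds$ as a test function.

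{\bf 2.} On a section $s<0$ we have $\Delta_y\hat\psi=f+\dv{\bf f}-d_0z_s$, with $\hat\psi_r={\bf f}\cdot{\bf e}_r$ on the boundary. The two-dimensional Neumann estimate commutes with $\partial_\theta$, and it bounds $[\partial\hat\psi]_1$ on $s<0$. For $s>0$ we use the Dirichlet estimate
\begin{equation}\label{slice}
\|u\|_{W^{2,7/2}(\DD)}\lesssim\|\Delta_yu\|_{L^{7/2}(\DD)}+\|(u^\circ,u^\circ_\theta)\|_{W^{1,7/2}(\DD)}\quad\text{if }u^\circ=u\text{ on }\partial\DD .
\end{equation}
It remains to bound $Y=\chi(s+3)\partial_y\hat\psi$ and $Y_\theta$, given that $[Y_s]$ is bounded. The function $\sigma^n\partial_\theta^nY$ is the convolution of $\sigma^n\partial_\theta^nY_s$ with $e^{-ns/\ell}{\bf 1}_{s>0}$. For $n\ge1$ this kernel has integral $\ell/n$. Since $\sigma\ge e^{-3}\sigma_*$ on $[-2,3\ell]$, we obtain $[Y]+[Y_\theta]\lesssim\ell[Y_s]$ on $s<3\ell$.

The same two steps, with $z=g$ on all of $\partial\mathcal C$ and $\lambda=0$, prove (ii).

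{\bf 3.} For (i), split the data by a cut-off function that varies in $-5\le s\le-4$. For the upstream part, choose $\lambda_1$ by $\pi d_0\lambda_1=\int f$, and solve the conormal problem on all of $\partial\N$ in the form $u+\lambda_1s\chi$ with $\partial u\in L^2$. The Lax--Milgram theorem, Poincar\'e's inequality in the pipe and local elliptic estimates give the required bound. The angular derivatives are controlled because, for $s>-4$, $u$ is a constant plus decaying modes.

The downstream part of the data, and the remaining error on $\Gamma^+$, are treated by Steps 1 and 2. Multiply that solution by $\chi(s+L)$. It is $O(e^{\kappa_1s})$ upstream, while $\mathbb A-\mathbb A_0=O(e^{-\kappa_1(s+L)})$. The resulting error therefore has relative size $\preceq e^{-\kappa_1L}$, and a Neumann series removes it.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Llip}]
Apply Steps 1 and 2 with $g=-\chi(s+3)\partial_s(e^{-\kappa_ks}J_k(\mathfrak j_kr)e^{ik\theta})$, and add the incident mode. Rotation invariance gives the form $\Phi_ke^{ik\theta}$ and $\lambda=0$. For $s>0$, $\phi_s$ has zero Dirichlet data, so it is $O(e^{-2s})$. Hence $\phi$ converges to a harmonic function $c_kr^ke^{ik\theta}$.

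Consider $z=\partial_s\Phi_k\cos k\theta$ in the sector $|\theta|<\pi/(2k)$. It vanishes on the sides and on $\Gamma^+$. It is negative for $s\ll0$, because $J_k(\mathfrak j_kr)\gtrsim r^k$. Testing its equation with $z^+$ gives $z\le0$, and Hopf's lemma gives $z_r>0$ on $\Gamma^+$. Since $\Phi_k$ is $C^1$, we have $\partial_r\Phi_k(0,1)=0$. Therefore $kc_k=\int_0^\infty\partial_r\partial_s\Phi_k(s,1)\,ds>0$.
\end{proof}

\subsection{The nonlinear problem}
For $\ell/2\le s\le3\ell$ we have $\tilde\Delta=\Delta_y$ and $\mathcal K=0$. Multiplying \eqref{far} by powers of $\e$, we write the system there as
\begin{equation}\label{LQ}
\mathcal L_0U=\mathcal Q(U,\lambda),\qquad \mathcal L_0U:=\big(d_0\psi_{ss}+\Delta_y\psi,\ \ \Xi_{ss}+\Delta_y\Xi,\ \ U_s|_{\partial\mathcal C}\big).
\end{equation}
Let $\zeta_1=\chi(s-\ell)$ and $\zeta_2=1-\chi(s-2\ell)$.

\begin{problem}\label{P2}
Given a pair $W$ on $\{2\ell\le s\le2\ell+3\}$, find $(V,\lambda)$ satisfying \eqref{phys}--\eqref{gauge} for $s\le2\ell$, and
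\begin{equation}\label{eqV}
\mathcal L_0V=\zeta_2\mathcal Q\big(V+(1-\zeta_2)W,\lambda\big)+[\mathcal L_0,\zeta_2]W\qquad\text{for }s\ge\ell .
\end{equation}
\end{problem}

Here $[\mathcal L_0,\zeta_2]$ is the commutator, and $[W]_{\rm I}$ is taken over the set on which $W$ is given. Let $\|V\|_\sharp$ be the supremum, over complex angles $|\operatorname{Im}\vartheta|\le\sigma_*/3$, of the $C^{10}$ norm of $V(s,r,\theta+\vartheta)$ on $\{|s-\ell|\le3\}$.

\begin{proposition}\label{Pnear}
There is a pair $U^{\rm lin}$, vanishing for $s\ge\ell/4$ and with $[U^{\rm lin}]_{\rm I}\preceq\e^{3/5}$ even without the weight, such that the following holds. If $[W]_{\rm I}\le\e^{6/5}$, then Problem \ref{P2} has a solution with
\[
|\lambda|+[V-U^{\rm lin}]_{\rm I}+\e^{1/100}\|V\|_\sharp\preceq\e^{6/5}.
\]
In the norm on the left, the solution is a Lipschitz function of $W$ with constant $\preceq1$.
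\end{proposition}

\begin{proof}
{\bf 1.} We expand \eqref{ansatz} on $-8\le s\le3\ell$. Below, dots denote analytic functions of $(U,\partial U,\lambda,\e,{\bf d},\partial\varphi_*-{\bf e}_1)$ that vanish to second order, with coefficients $\preceq1$. At $\tau=0$ we have $a'=0$, $b'=-2$ and $\phi_0=-y_2^2$. Hence ${\bf X}=(s,y)+{\bf Y}+\cdots$, where ${\bf Y}=\chi{\bf Z}+(0,\chi_-\Xi)$ and
\[
{\bf Z}=\Big(\frac\e2\big((s-s_2)^2-|y|^2\big)-{\bf d}\cdot y,\ \ (s-s_1){\bf d}+\e(s-s_2)(y_1,-y_2)\Big).
\]
Also $\varphi\circ{\bf X}=s+{\bf Y}\cdot{\bf e}_1+\phi^E+\cdots$, where $\phi^E=\hat\psi+\chi\phi^\infty+\varphi_*-s$. Therefore
\begin{equation}\label{expand}
\begin{aligned}
{\bf M}&={\bf e}_1+\mathbb A_0\partial\phi^E+\big((\dv{\bf Y}){\bf e}_1-{\bf Y}_s\big)+\cdots,\\
|{\bf u}|^2\circ{\bf X}&=1+2\phi^E_s+\cdots .
\end{aligned}
\end{equation}
The field in parentheses is divergence free. For $s\le-7$ we have instead ${\bf M}={\bf M}_\N+\mathbb A\partial\psi+O(|\partial\psi|^2)$, where ${\bf M}_\N$ is the mass flux of $\varphi_\N$. In \eqref{LQ}, the only first-order term of $\mathcal Q$ is $\partial_y\psi$, in the boundary condition for $\Xi$.

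{\bf 2.} Let $\phi^{\rm in}$ be the sum of the two modes in Lemma \ref{Lpipe}, and set
\[
\psi^{\rm lin}=\chi(s+L)\big(\phi^{\rm lin}-(1-\chi_-)\phi^{\rm in}-\chi\phi^\infty\big).
\]
Let $\Xi^{\rm lin}$ be the bounded harmonic function in $\mathcal C$ with boundary values $(h^{\rm lin}-\chi{\bf Z}\cdot{\bf e}_r)y$. Its regularity at the lip follows from the proof of Lemma \ref{Lnear}(ii). By \eqref{linfar}, both functions are $O(\e^{3/5}e^{-|s|})$. We cut them off just before $s=\ell/4$, at a cost $O(\e^{8/5})$, and call the result $U^{\rm lin}$.

For $(U,\lambda)=(U^{\rm lin},0)$, Lemma \ref{Lpipe} gives $\phi^E=\phi^{\rm lin}+O(\e^{6/5})$ on $s\ge-8$. Also ${\bf Y}\cdot{\bf e}_r=h^{\rm lin}+O(\e^{8/5})$ on the boundary. So the first-order terms of \eqref{expand} satisfy \eqref{phys} up to these errors. Where $\chi_0\neq0$, the first-order flux equals ${\bf e}_1$. On $-L\le s\le-7$ we have $\psi^{\rm lin}=O(\e^{3/5}e^{\kappa_1s})$, so $(\mathbb A-\mathbb A_0)\partial\psi^{\rm lin}$ and the error made by $\chi(s+L)$ are $O(\e^{6/5})$.

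Patch the first-order fluxes with cut-off functions of $s$. This gives a field ${\bf M}^0$ that is tangent to $\partial\N$, equals ${\bf M}_\N$ for $s\le-L$, equals ${\bf e}_1$ for $s\ge\ell/4$, and satisfies
\[
[\dv{\bf M}^0]+[{\bf M}(U^{\rm lin},0)-{\bf M}^0]_1\preceq\e^{6/5}\qquad\text{on }s<3\ell.
\]
The errors in all other equations are also $\preceq\e^{6/5}$.

{\bf 3.} Write $V=U^{\rm lin}+(\psi^1,\Xi^1)$ and ${\bf Y}^1=(0,\chi_-\Xi^1)$. Define the remainder ${\bf f}^1$ by
\[
{\bf M}={\bf M}^0+\mathbb A\partial\hat\psi^1+\big((\dv{\bf Y}^1){\bf e}_1-{\bf Y}^1_s\big)-{\bf f}^1 .
\]
Then \eqref{phys}--\eqref{gauge} become \eqref{mixed} for $(\psi^1,\lambda)$, followed by \eqref{dir} for $\Xi^1$. The boundary datum of the second problem is
\[
\chi(s+3)\,(y\otimes y+\chi_0\,y^\perp\otimes y^\perp)(\partial_y\psi^1-{\bf f}^1_\perp),
\]
where ${\bf f}^1_\perp$ is the transverse part of ${\bf f}^1$. This datum vanishes on $\Gamma^-$, by the conormal condition in \eqref{mixed}.

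For $s\ge\ell/2$, these equations differ from \eqref{LQ} only by invertible factors $I+O(\e\ell+|\lambda|)$. We interpolate the factors on $\ell/2\le s\le\ell-4$ and use \eqref{eqV} beyond. Then all data vanish for $s\ge2\ell+2$.

On the ball $|\lambda|+[(\psi^1,\Xi^1)]_{\rm I}\le\e^{1.1}$, the unweighted norms are $\lesssim e^{3\beta\ell}\e^{1.1}\le\e$. By Step 1 and the algebra property, the remainders have Lipschitz constant $\preceq\e^{3/5}$ on this ball. At its center they are $\preceq\e^{6/5}+[W]_{\rm I}$. Lemma \ref{Lnear} and the contraction principle give the solution, its bound in $[\cdot]_{\rm I}$, and its Lipschitz dependence on $W$.

{\bf 4.} On $|s-\ell|\le4$ we have $\sigma>\sigma_*/3$. So $V$ extends to complex angles, with $W^{2,7/2}$ norm $\lesssim e^{\beta\ell}[V-U^{\rm lin}]_{\rm I}$, and so does each $\partial_\theta^nV$. The extension solves \eqref{LQ}, and $\mathcal Q(0,\lambda)=O(\e^2)$.

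If $u$ has compact support and $u_s=g$ on $\partial\mathcal C$, then the Dirichlet estimate for $u_s$ and \eqref{slice} give
\[
\|u\|_{W^{2,7/2}}\lesssim\|d\,u_{ss}+\Delta_yu\|_{L^{7/2}}+\|(g,u,u_\theta)\|_{W^{1,7/2}} .
\]
Apply this to cut-off difference quotients in $s$ of $\partial_s^i\partial_\theta^nV$, first for $\psi$ and then for $\Xi$. The highest-order terms in the remainders have small coefficients and are absorbed. The term $u_\theta$ is controlled by the $W^{2,7/2}$ norm of $\partial_s^i\partial_\theta^{n+1}V$. Induction on $i$, and on $n$ for fixed $i$, bounds all tangential derivatives of $V$ in $W^{2,7/2}$ on slightly smaller sets.

Thus the boundary values are smooth. Schauder estimates for the Dirichlet problem, applied first to $\Xi$ and then to $\psi$, give $\|V\|_\sharp\lesssim e^{\beta\ell}[V-U^{\rm lin}]_{\rm I}+\e^2$. The same argument applies to the difference of two solutions.
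\end{proof}

\section{Free boundary problem in the far field}\label{s5}
In this section functions are defined on all of $\mathcal C$, and $\bD=(\partial_s,\nabla)$. In the linear operators, and in the powers of $t$ that occur in the norms, the background coefficients are evaluated at $\tilde\tau$. Thus $t=1$ and $\nabla=\partial_y$ for $s\le3\ell$, and nothing changes for $s\ge6\ell$.

\subsection{Function spaces}
Let $\mathcal P_m$ be the space of polynomials in $y$ of degree at most $m$. Let $P_m$ be the $L^2(\DD)$-orthogonal projection onto $\mathcal Z_m=\mathcal P_m\ominus\mathcal P_{m-1}$. Put $\sm=\sum mP_m$, $\langle\sm\rangle=1+\sm$ and $\mathsf k=-i\partial_\theta$.

The Zernike polynomials $R_m^{|k|}(r)e^{ik\theta}$, with $|k|\le m$ and $m-k$ even, form an orthogonal basis of $\mathcal Z_m$. They satisfy $|R_m^{|k|}|\le R_m^{|k|}(1)=1$ and have squared norm $\pi/(m+1)$. Let $\mathcal H_m\subset\mathcal Z_m$ consist of the homogeneous harmonic polynomials of degree $m$. Let $\mathcal W_m$ consist of the elements of $\mathcal Z_m\oplus\mathcal Z_{m-2}$ that vanish on $\partial\DD$. Then $\mathcal P_M$ is the direct sum of the spaces $\mathcal H_m$ and $\mathcal W_m$ with $m\le M$. In the next lemma, $\|\cdot\|$ is the norm of $L^2(\DD)$.

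\begin{lemma}\label{Lpoly}
\begin{itemize}
\item[(a)] If $f\in\mathcal Z_m$, then $\|P_n\partial_if\|\le2(m+1)\|f\|$ for all $n$.
\item[(b)] If $f\in\mathcal H_m+\mathcal W_m$, then $\partial_if\in\mathcal Z_{m-1}$ and $m\|f\|\lesssim\|\partial_yf\|$.
\item[(c)] If $T$ is bounded on $L^2(\DD)$ and $T\mathcal P_m\subset\mathcal P_m$ for all $m$, then $\|\mathsf a(\sm)Tf\|\le\|T\|\,\|\mathsf a(\sm)f\|$ for every nondecreasing weight $\mathsf a\geq0$. If $T\mathcal P_m\subset\mathcal P_{m+1}$, the same holds with $\mathsf a(\sm+1)$ on the right.
\end{itemize}
\end{lemma}
\begin{proof}
(a) For $g\in\mathcal Z_n$ with $n<m$, we have $\int_\DD g\,\partial_if=\int_{\partial\DD}y_ifg$. Now use $\|f\|^2_{L^2(\partial\DD)}=2(m+1)\|f\|^2$.

(b) The claim is clear on $\mathcal H_m$, and $\mathcal H_m$ is orthogonal to $\mathcal W_m$ for the Dirichlet integral. If $f\in\mathcal W_m$, then $f\perp\mathcal P_{m-3}$, so integration by parts gives $\partial_if\perp\mathcal P_{m-2}$. Moreover, $m\|P_mf\|^2=\langle y\cdot\partial_yf,P_mf\rangle$. Finally, $(m-1)\|P_{m-2}f\|^2=(m+1)\|P_mf\|^2$, because the two traces cancel.

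(c) This follows from the identity
\[
\|\mathsf a(\sm)f\|^2=\mathsf a(0)^2\|f\|^2+\sum_{m\ge0}\big(\mathsf a(m+1)^2-\mathsf a(m)^2\big)\operatorname{dist}(f,\mathcal P_m)^2.\qedhere
\]
\end{proof}

Fix small constants $\tau_0\le1/6$ and $\bar\sigma\le\sigma_*/48$. Let $\fr(\tau)$ equal $0$ for $\tau\le\tau_0$, equal $1$ for $\tau\ge2\tau_0$, and be linear in between. Set
\[
\sigma_1=\frac{\sigma_*}4\Big(1-\frac{\tau^+}{3\tau_0}\Big)^+,\qquad \sigma_2=\bar\sigma\fr\,(1+e^{-\tau/8}),\qquad \fe_j(m)=\frac{m^2}{m+j},
\]
with $\fe_0(0)=0$. For $0\le i\le3$ and $j\ge0$, define
\begin{gather*}
\mathsf w_{ij}=\frac{\fr^j}{j!}\langle\sm\rangle^{3-i}\exp\big(\sigma_1|\mathsf k|+\sigma_2\fe_j(\sm)\big),\qquad |f|_j(s)=\sum_{i=0}^3\|\mathsf w_{ij}\partial_s^{i+j}f\|_{L^2(\DD)},\\
\|f\|_{\infty,\alpha}=\sum_j\sup_st^{-\alpha}|f|_j,\qquad
\|f\|_\alpha=\sum_j\sup_{s_0}\Big(\int_{s_0}^{s_0+1}t^{-2\alpha}|f|_j^2\,ds\Big)^{1/2}.
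\end{gather*}
The norm $\|f\|_{{\rm av},\alpha}$ is defined like $\|f\|_\alpha$, but with $d\tau$ and unit intervals in $\tau$. Thus $\|f\|_{{\rm av},\alpha}\lesssim\|f\|_\alpha\le\|f\|_{\infty,\alpha}$. A star on a norm means that $|\mathsf k|$ is replaced by $\sm$ in $\mathsf w_{ij}$. This increases the norm, and makes no difference for $\tau\ge1/2$.

For $\tau\le\tau_0$ these norms require analyticity only in $\theta$, so cut-offs in $s$ are allowed there. For $\tau\ge2\tau_0$ they require analyticity in all variables. The factor $\langle\sm\rangle^{3-i}$ ensures that $\|f\|_0$ controls $\sup|f|$.

Where $\fr>0$, the background coefficients are analytic in $\tau$. For example, $|\partial_s^nb^{\pm1}|\le(C\e)^nn!\,b^{\pm1}$. Where $\fr=0$, only finitely many derivatives occur, and they have relative size $O(\e)$. Hence all commutators of $\partial_s^{i+j}$ with these coefficients have relative size $O(\e)$ in our norms, and we absorb them without further comment.

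Let $Ef$ be the solution of $\Delta Ef=0$ on each section with $Ef=f$ on $\partial\DD$.

\begin{lemma}\label{Lnorm}
Estimates {\rm(a)--(d)} hold for each of the three types of norm, and {\rm(a)--(c)} also hold with a star on every norm.
\begin{itemize}
\item[(a)] $\|fg\|_{\alpha+\alpha'}\lesssim\|f\|_{\infty,\alpha}\|g\|_{\alpha'}$.
\item[(b)] $\|\sm f\|_\alpha\lesssim\|\partial_yf\|_\alpha$ and $\|\partial_yf\|^*_\alpha\lesssim\|(\fe f,f_s,f)\|^*_\alpha$. Here $\fe$ acts as $\fe_j(\sm)\le\sm$ in the $j$-th term.
\item[(c)] If $u=0$ on $\partial\mathcal C$, then
\[
\|u\|_{\alpha-2}\lesssim\|\nabla u\|_\alpha,\qquad \|\nabla u\|_{\alpha-2}+\|\nabla^2u\|_\alpha\lesssim\|\Delta u\|_\alpha .
\]
If also $\Delta u=\nabla\cdot{\bf F}$, then $\|\nabla u\|_\alpha\lesssim\|{\bf F}\|_\alpha$.
\item[(d)] $\|\nabla^nEf\|^*_\alpha\lesssim\|\nabla^nf\|_\alpha$ for $n=1,2$. Also $\|\overline f\|^*_\alpha\le\|f\|^*_\alpha$ and $\|f-\overline f\|^*_{\alpha-2}\lesssim\|\nabla f\|^*_\alpha$.
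\item[(e)] If $\alpha'\le\alpha$, then $\|f\|_{\infty,(\alpha+\alpha')/2}\lesssim\|f\|_{\alpha'}+\|f_s\|_\alpha+\|\nabla f\|_{\alpha+1}$. The last term is needed only on $\tau\le1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The function $\fe_j(m)$ increases with $m$. By the Cauchy--Schwarz inequality, $\fe_{j'+j''}(m+n)\le\fe_{j'}(m)+\fe_{j''}(n)$. Expand $\partial_s^{i+j}(fg)$ by Leibniz' rule, with $i=i'+i''$ and $j=j'+j''$.

Multiplication by a normalized Zernike polynomial of degree $m$ has norm $\lesssim\langle m\rangle^{1/2}$, shifts $\mathsf k$ by a fixed amount, and maps $\mathcal Z_n$ into $\bigoplus_{|l-n|\le m}\mathcal Z_l$. For $n\ge m$ we have $\langle l\rangle^{3-i}\lesssim\langle n\rangle^{3-i''}\langle m\rangle^{-i'}$. Summing over $n\ge m$ costs a factor $\langle m\rangle^{1/2}$, and so does summing over the basis of $\mathcal Z_m$. Since $\langle m\rangle^{3/2-3}$ is square summable, and the case $n<m$ is symmetric, we get $|fg|_j\lesssim\sum_{j'+j''=j}|f|_{j'}|g|_{j''}$.

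(b) The first estimate follows from Lemma \ref{Lpoly}(b), because weights at neighboring indices are comparable. For the second, note that $\sigma_1+\sigma_2\ge\bar\sigma$ and
\[
\frac m{m+j}\le\partial_m\fe_j(m)\le\min\Big\{1,\frac{2m}{m+j}\Big\}.
\]
Hence the matrix $\frac{1+m}{1+m+j}\exp\big(-\bar\sigma(\fe_j(m)-\fe_j(n))\big)$, $n<m$, has row and column sums bounded uniformly in $j$. By Lemma \ref{Lpoly}(a) and Schur's test, $\partial_y$ is dominated in the $j$-th term by $1+\sm+j\le1+\fe_j+2j$. Finally, $j|f|^*_j\le|f_s|^*_{j-1}$.

(c) The first estimate follows by expanding $u$ in the spaces $\mathcal W_m$, and using Lemma \ref{Lpoly}(b) and Poincar\'e's inequality in $y_2$.

The map $u\mapsto\Delta((1-|y|^2)u)$ is injective on $\mathcal P_m$, hence bijective. So $\nabla^2\Delta^{-1}$ and $\nabla\Delta^{-1}\nabla\cdot$ preserve degree, and $\nabla\Delta^{-1}$ raises it by one. Their $L^2$ norms are at most $1$, $1$ and $Cb$. The first of these bounds is the $H^2$ estimate on the convex domain $X_0(\DD)$ \cite[Chapter 3]{Gr}. Lemma \ref{Lpoly}(c) now gives the starred estimates. Where $\sigma_1>0$, we have $\Delta=\Delta_y+O(\tau_0)\partial_y^2$, and $\Delta_y$ commutes with $\mathsf k$. The unstarred estimates follow by perturbation if $\tau_0$ is small.

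(d) By (c), $\|\nabla^nEf\|^*_\alpha\lesssim\|\nabla^nf\|^*_\alpha$. Where $\sigma_1>0$, first replace $f$ by its $\Delta_y$-harmonic extension. This step is bounded in the unstarred norm, and $\sm=|\mathsf k|$ on its range. The estimates for averages follow from Lemma \ref{Lpoly}(c), applied to $f\mapsto\overline f$ and to $\partial_2f\mapsto f-\overline f$. Indeed, $\overline{y_2^{2n}}=(1-y_1^2)^n/(2n+1)$.

(e) We have $\frac d{ds}|f|_j\le|f_s|_j+C\e(|f_s|_{j-1}+|\sm f|_j){\bf 1}_{\tau\le2\tau_0}$. Integrate the resulting inequality for $|f|_j^2$ over unit intervals, and use (b).
\end{proof}

\subsection{Two basic estimates}
The constants in this subsection are independent of $\alpha$, provided that $\e|\alpha|$ is small. Throughout, $d\in\{d_0,1\}$.

\begin{lemma}\label{Lell}
If $\tau_0$ and $\bar\sigma$ are small, then the problem
\[
d\,u_{ss}+\Delta u=\partial_sF_0+\nabla\cdot{\bf F}+F_*\ \text{ in }\mathcal C,\qquad u=0\ \text{ on }\partial\mathcal C
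\]
has a solution with $\|\bD u\|_\alpha\lesssim\|(F_0,{\bf F},F_*)\|_\alpha$. It is unique among $H^1_{\rm loc}$ solutions that grow at most like a power of $t$.
\end{lemma}

\begin{proof}
Uniqueness follows from the energy estimate with the weight $e^{-\epsilon_0|s|}$, for a small constant $\epsilon_0$. For existence, it suffices to bound the Galerkin approximations with values in $\bigoplus_{m\le M}\mathcal W_m$, uniformly in $M$.

Fix $i,j,s_0$, and put
\[
z=\partial_s^{i+j}u,\qquad \mathsf a=e^{-\epsilon_0|s-s_0|}t^{-\alpha}\mathsf w_{ij},\qquad I_{ij}=\sup_{s_0}\|\mathsf a\bD z\|_{L^2(\mathcal C)} .
\]
We set $I_{4j}=I_{i,-1}=0$. The function $\mathsf a^2z$ does not vanish on the boundary, so it is not a test function. Instead, for $\eta=\sum\eta_m$ with $\eta_m\in\mathcal W_m$, define $\mathsf T\eta=\sum\mathsf a(m)^2\eta_m$. Here $\mathsf a(m)$ is $\mathsf a$ with $\sm$ replaced by $m$. We test the equation for $z$ with $\mathsf Tz$.

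By Lemma \ref{Lpoly}(b), the spaces $\mathcal W_m$ are mutually orthogonal for the form $\langle\nabla\cdot\,,\nabla\cdot\,\rangle$, whatever $a$ and $b$ are. Hence
\[
\langle\nabla z,\nabla\mathsf Tz\rangle\gtrsim\|\mathsf a\nabla z\|^2,\qquad \|\mathsf a^{-1}\nabla\mathsf Tz\|\lesssim\|\mathsf a\nabla z\| .
\]
Where $\sigma_1>0$, this holds for $\partial_y$ by rotation invariance, and then for $\nabla$ by perturbation.

For the derivative along the jet, write $\mathsf a^{-1}\mathsf T\eta=\mathsf a\eta+\mathcal E\eta$, where
\[
\mathcal E\eta=\sum_m\frac{\mathsf a(m)^2-\mathsf a(m-2)^2}{\mathsf a(m-2)}P_{m-2}\eta_m .
\]
The relative increment of $\mathsf a$ from $m-2$ to $m$ is $\lesssim\sigma_2\frac m{m+j}+\frac{3-i}m$, and $\|\eta_m\|\lesssim m^{-1}\|\partial_y\eta_m\|$. Thus
\[
\|\mathcal E\eta\|\lesssim\frac{\sigma_2}{j+1}\|\mathsf a\partial_y\eta\|+(3-i)\|\langle\sm\rangle^{-1}\mathsf a\partial_y\eta\| .
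\]
Since $\sigma_2\le2\bar\sigma\fr$, this gives
\[
\|\mathcal Ez_s\|_{L^2(\mathcal C)}\lesssim\bar\sigma I_{i,j+1}+I_{i+1,j}.
\]
This is the step that requires analyticity in $s$ and the particular weight $\fe_j$.

It remains to consider $\mathsf T_s$. The logarithmic derivative of $\mathsf a(m)$ is $O(\epsilon_0+\e|\alpha|+\e m)+\e j\fr'/\fr$. Using Lemma \ref{Lpoly}(b), the bound $(j/\fr)\mathsf w_{ij}\le\mathsf w_{i,j-1}$, and the estimate of $\mathcal E$, we get
\[
\|\mathsf a^{-1}\mathsf T_sz\|_{L^2(\mathcal C)}\lesssim(\epsilon_0+\e|\alpha|+\e)I_{ij}+\e(I_{i,j-1}+I_{i+1,j-1}).
\]
The term $F_*$ is handled by Poincar\'e's inequality. The energy identity therefore gives
\[
I_{ij}\lesssim G_{ij}+\bar\sigma I_{i,j+1}+I_{i+1,j}+\e(I_{i,j-1}+I_{i+1,j-1}),
\]
where $\sum G_{ij}\lesssim\|(F_0,{\bf F},F_*)\|_\alpha+\e\sum I_{ij}$. Multiply by $C_1^i$ with $C_1$ large, sum over $i$ and $j$, and take $\bar\sigma$ small. This proves the estimate, provided that the sum is finite.

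To see that it is finite, repeat the computation with the scalar weight $\fr^j/j!$ in place of $\mathsf w_{ij}$. Then $\mathcal E=0$, and the partial sums over $j\le J$ are bounded. For fixed $M$ the two weights are equivalent.
\end{proof}

\begin{lemma}\label{Lint}
Let $Y'+\nu Y=R$ with $\nu\in\{0,1\}$, and let $Y=0$ for $s\le\ell$. If $\alpha+\nu\ge1/16$, then
\begin{gather}
\|Y\|^*_{\infty,\alpha}\lesssim(\alpha+\nu)^{-1/2}\|R\|^*_{{\rm av},\alpha},\label{I1}\\
\|\partial_yY\|^*_{{\rm av},\alpha+1/8}+\ell^{-1}\|\partial_yY\|^*_{\alpha+1/8}\lesssim\|R\|^*_\alpha .\label{I2}
\end{gather}
If $\nu=0$ and $\alpha\ge0$, then
\begin{equation}\label{I3}
\|(Y,\partial_yY)\|^*_\alpha\lesssim\ell\,\|R\|^*_{\alpha-3/16}.
\end{equation}
If $Y$ is given only for $\tau\ge1/2$, these estimates hold on $\tau\ge1$, with the norm of $Y$ on $1/2\le\tau\le1$ added on the right.
\end{lemma}

\begin{proof}
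The function $Y_{ij}=\mathsf w^*_{ij}\partial_s^{i+j}Y$ solves
\[
Y_{ij}'+(\nu+\Lambda)Y_{ij}=\mathsf w^*_{ij}\partial_s^{i+j}R+R_{ij},\qquad \Lambda=-\sigma_1'\sm-\sigma_2'\fe_j\ge c\,t^{-1/8}\fe_j .
\]
The term $R_{ij}$ comes from $\fr'$. It is supported in $\tau\le1/2$ and is $O(\e|Y'|^*_{j-1})$, so it can be absorbed. Duhamel's formula and the Cauchy--Schwarz inequality give \eqref{I1}.

By Lemma \ref{Lnorm}(b) and $Y_s=\e Y'$, it suffices in \eqref{I2} to estimate $t^{-1/8}\fe_jY_{ij}$. On each $\mathcal Z_m$, the Duhamel kernel from $\tau_1$ to $\tau$ is bounded by
\[
e^{-(\alpha+\nu)(\tau-\tau_1)}\,x\,e^{-cx(\tau-\tau_1)},\qquad x=t^{-1/8}\fe_j(m).
\]
Let $h$ be the length in $\tau$ of the intervals in the norm, so that $h=1$ or $h=\e$. The part $\tau-\tau_1\le h$ is bounded on $L^2$, uniformly in $m$, by Schur's test. On the remaining part, the kernel is at most $Ce^{-(\tau-\tau_1)/16}/(\tau-\tau_1)$, whose integral is $\lesssim1+|\ln h|$. This proves \eqref{I2}.

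For \eqref{I3}, argue in the same way when $\tau-\tau_1\le1$. When $\tau-\tau_1\ge1$, use $\fe_j\exp(-\int_{\tau_1}^\tau\Lambda)\lesssim e^{\tau_1/8}$ and $\int_0^\tau e^{(\alpha-1/16)\tau_1}d\tau_1\lesssim t^\alpha$. For the last assertion, multiply each $Y_{ij}$ by a cut-off function of $\tau$.
\end{proof}

We combine the two lemmas. For $G$ vanishing on $s\le\ell$, consider
\begin{equation}\label{model}
d\,u_{ss}+\Delta u=f\ \text{ in }\mathcal C,\qquad u'=G\ \text{ on }\partial\mathcal C,\qquad u=0\ \text{ on }\partial\mathcal C\cap\{s\le\ell\}.
\end{equation}

\begin{lemma}\label{Lmodel}
If $f$, $G$ and $\bD G$ have finite norms for some exponent, then \eqref{model} has a unique solution that grows at most like a power of $t$. With $H=Eu$, it satisfies
\begin{gather}
\|(u_s,\bD u_s,\nabla^2(u-H))\|_\alpha\lesssim\|f\|_\alpha+\e\|(G,\bD G,\nabla H)\|_\alpha,\label{B1}\\
\|(\nabla^nH)'\|^*_\alpha\lesssim\|(\nabla^nG,\nabla^nH)\|_\alpha\ \ (n=1,2),\qquad \|H'\|^*_\alpha\lesssim\|(G,\nabla G,\nabla H)\|_\alpha,\label{B2}\\
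\|\nabla^2H\|_{{\rm av},\alpha+1/8}+\ell^{-1}\|\nabla^2H\|_{\alpha+1/8}\lesssim\|(\nabla G,\nabla H)\|_\alpha\qquad(\alpha\ge-1/2).\label{B3}
\end{gather}
Estimate \eqref{B2} also holds for the averaged norms.
\end{lemma}

\begin{proof}
The function $H=E\int EG\,d\tau$ is determined by $G$, and it has finite starred norms on bounded intervals. The difference $H'-EG$ vanishes on the boundary, and $\Delta H'=2\tilde\tau'\,\nabla\cdot(\mathbb S\nabla H)$. So Lemma \ref{Lnorm}(c),(d) give \eqref{B2}. By \eqref{I1} with a large exponent, $H$ and $\nabla H$ grow at most like a power of $t$. Since $\Delta H=0$, all of $\nabla^2H$ is expressed through $\nabla_1\nabla H$. Hence \eqref{B3} follows from \eqref{B2} and from \eqref{I2} with $Y=\nabla H$ and $\nu=1$.

Lemma \ref{Lell}, with right-hand side $f-d\,\partial_sH_s$, gives $u-H$. The function $u_s-\e G$ vanishes on the boundary, belongs to $H^1_{\rm loc}$ by difference quotients, and
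\[
(d\,\partial_s^2+\Delta)u_s=f_s+2\e\tilde\tau'\,\nabla\cdot(\mathbb S\nabla u).
\]
By Lemma \ref{Lell}, $\|\bD u_s\|_\alpha\lesssim\|f\|_\alpha+\e\|(\bD G,\nabla u)\|_\alpha$. Finally, $\Delta(u-H)=f-d\,u_{ss}$, and Lemma \ref{Lnorm}(c) gives \eqref{B1}.
\end{proof}

\subsection{The linearized problem}
We measure velocities and deformations, respectively, by
\[
\|f\|_{\mathcal V}=\|f\|_{\infty,-1/4}+\|\bD f\|_0,\qquad \|f\|_{\mathcal G}=\|f\|_{\infty,0}+\|f_s\|_0+\|\nabla f\|_{1/8}.
\]
For $W=(\e\Psi,\Xi)$, put
\[
\|W\|_{\rm II}=\|(\Psi,\Psi_s,{\bf v},\Xi')\|_{\mathcal V}+\|(\Xi,\nabla\Xi)\|_{\mathcal G}.
\]
Consider the linear problem
\begin{equation}\label{lin}
\begin{cases}
d_0\Psi_{ss}+\Delta\Psi=f,\qquad \Xi_{ss}+\Delta\Xi=\e{\bf k}&\text{in }\mathcal C,\\
\Psi'=g-\zeta_1(\Psi+\fg N\cdot\Xi),\qquad \Xi'=\zeta_1({\bf v}-\mathcal K\Xi)-{\bf f}&\text{on }\partial\mathcal C,\\
\Psi=0,\qquad\Xi=0&\text{on }\partial\mathcal C\cap\{s\le\ell\}.
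\end{cases}
\end{equation}

\begin{proposition}\label{Plin}
Suppose that ${\bf f}=(f_1,f_2)$ and $g$ vanish for $s\le\ell$, and that $f=f_0'+\nabla\cdot{\bf f}$ for $\tau\ge1/2$. Then \eqref{lin} has a solution, depending linearly on the data, with
\[
\|W\|_{\rm II}\preceq\mathfrak d:=\|(f,{\bf k},f_0)\|_0+\|{\bf f}\|_{\mathcal V}+\|g\|_{\infty,-1/4}+\|\bD g\|_{-1/4}.
\]
\end{proposition}

\begin{proof}
We first find a solution with polynomial growth, and then lower the exponent.

{\bf 1.} The function $\vartheta=\overline{\nabla_2\Xi_1}$ depends only on the boundary values of $\Xi$, so it equals $\overline{\nabla_2E\Xi_1}$. By Lemma \ref{Lnorm}(b),(d) and Lemma \ref{Lpoly}(c), we have $\|\vartheta\|^*_\alpha\lesssim\|\nabla\Xi\|_\alpha$ and $\|(\vartheta_s,\partial_1\vartheta)\|^*_\alpha\lesssim\|(\nabla\Xi,\bD\nabla\Xi)\|_\alpha$. Since $\varsigma b\lesssim\ell^{-2}t^{-1}$, it follows that
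\begin{equation}\label{K}
\|\mathcal K\Xi\|_{\alpha-2}\lesssim\|\nabla\Xi\|_\alpha,\qquad \|\bD\mathcal K\Xi\|_\alpha\lesssim\|\nabla\Xi\|_\alpha+\ell^{-2}\|\bD\nabla\Xi\|_{\alpha+1}.
\end{equation}

For a large constant $K$, set
\begin{align*}
\mathsf N_1&=\|(\Psi,\bD\Psi,\bD^2\Psi,\Xi,\bD\Xi,\bD\Xi_s)\|_K,\\
\mathsf N_2&=\|\nabla^2\Xi\|_{{\rm av},K+1/8}+\ell^{-1}\|\nabla^2\Xi\|_{K+1/8}.
\end{align*}
Insert a given pair $(\Psi,\Xi)$ into the right-hand sides of the boundary conditions, and solve the two resulting problems \eqref{model}.

The coefficient $\fg N$ is linear in $y$, is $O(t^{-2})$, and has bounded $\nabla$-gradient. Hence $G=\zeta_1(\Psi+\fg N\cdot\Xi)$ satisfies $\|(G,\bD G)\|_K\lesssim\mathsf N_1$ and $\|\nabla^2G\|_{{\rm av},K}\lesssim\mathsf N_1+\mathsf N_2$. By \eqref{K}, $G=\zeta_1({\bf v}-\mathcal K\Xi)$ satisfies $\|(G,\bD G)\|_K\lesssim\mathsf N_1+\ell^{-1}\mathsf N_2$.

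Apply \eqref{B2} and \eqref{I1}, with $n\le2$ for $\Psi$ and $n\le1$ for $\Xi$. The terms $\nabla^nH$ on the right are absorbed for large $K$. Use \eqref{B3} for $\nabla^2E\Xi$ and for the contribution of $g$ to $\nabla^2E\Psi$, and use \eqref{B1} for the rest. The new pair then satisfies
\[
\mathsf N_1^{\rm new}\lesssim(K^{-1/2}+\e)(\mathsf N_1+\mathsf N_2)+\ell\mathfrak d,\qquad \mathsf N_2^{\rm new}\lesssim\mathsf N_1+\ell^{-1}\mathsf N_2+\mathfrak d .
\]
For a fixed large $K$, the map is a contraction in the norm $\mathsf N_1+K^{-1/4}\mathsf N_2$. This gives a solution.

Write $u=O(\alpha)$ if $\|u\|_\alpha\preceq\mathfrak d$, and $u=O_\infty(\alpha)$ if $\|u\|_{\infty,\alpha}\preceq\mathfrak d$. Using also \eqref{B1} for $\Xi$, divided by $\e$, we have shown the following for $\alpha=K+1/8$:
\begin{equation}\label{Ha}
\Psi,\ \bD\Psi,\ \bD^2\Psi,\ \Xi,\ \bD\Xi,\ \bD^2\Xi,\ \Xi',\ \bD\Xi'=O(\alpha).
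\end{equation}

{\bf Claim:} If \eqref{Ha} holds with $\alpha\ge1/8$, and $\alpha_1=\max\{0,\alpha-3/16\}$, then
\begin{gather}
\Psi,\ \Psi_s,\ {\bf v},\ \Xi'=O_\infty(\alpha-3/8),\label{C1}\\
\Xi,\ \nabla\Xi,\ \bD\Psi,\ \bD^2\Psi,\ \bD\Xi'=O(\alpha_1),\qquad \nabla^2\Xi=O(\alpha_1+1/8).\label{C2}
\end{gather}

The Claim implies \eqref{Ha} with the exponent $\max\{1/8,\alpha-1/16\}$. After a number of steps that is independent of $L$, we reach $\alpha=1/8$. Then \eqref{C1}, \eqref{C2} and Lemma \ref{Lnorm}(e) give the proposition.

On bounded $\tau$-intervals the Claim follows from \eqref{Ha}. In Steps 2 and 3 we therefore work on $\tau\ge1/2$, where the stars play no role. We use the following consequence of Lemma \ref{Lnorm}(c),(e):
\begin{equation}\label{rule}
\begin{gathered}
\text{if $u=0$ on $\partial\mathcal C$ and $\nabla u=O(\alpha)$, then $u=O(\alpha-2)$ and $\overline{\nabla_2u}=0$;}\\
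\text{if $u=O(\alpha-2)$ and $u_s=O(\alpha)$, then $u=O_\infty(\alpha-1)$.}
\end{gathered}
\end{equation}

{\bf 2.} \emph{The velocities.} Let $H=E\Psi$. By Lemma \ref{Lnorm}(c), \eqref{B2} and \eqref{rule}, both $\Psi-H$ and $\nabla(\Psi-H)$ are $O_\infty(\alpha-1)$. The functions
\[
h_0=H'+H+\fg N\cdot\Xi-g,\qquad {\bf h}=(h_1,h_2)=\Xi'-{\bf v}+\mathcal K\Xi+{\bf f}
\]
vanish on the boundary and have gradients $O(\alpha)$, so they are $O(\alpha-2)$. Moreover, $\bf h$ and $\mathcal K\Xi$ are $O_\infty(\alpha-1)$.

In particular, $H'+H=g+O(\alpha-2)$. Let $Y'+Y=g$, with $Y=0$ at $\tau=1/2$. Then $Y,\partial_1Y=O_\infty(-1/4)$ by \eqref{I1}. By \eqref{I1} and \eqref{I2},
\[
H-Y=O_\infty(\alpha-7/8),\qquad \partial_1(H-Y)=O(\alpha-3/4).
\]
Lemma \ref{Lnorm}(e) turns the second bound into $O_\infty(\alpha-3/8)$. Since $a'=O(t^{-1})$, this proves \eqref{C1} for $\Psi$ and $v_1$. The bound for $\Psi_s$ follows from \eqref{rule}, applied to $\Psi_s-\e(g-\Psi-\fg N\cdot\Xi)$.

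For $v_2$, put $P=\overline{\nabla_2\Psi}$ and $\xi=\overline{\Xi_2}$, so that $\overline{v_2}=P+\fs\xi$. From $\overline{\nabla_2h_0}=0$, the bound on $h_2$, and \eqref{back}, we get
\begin{align*}
P'+(\fs+1)P+(\fs+\fs'+\fs^2)\xi&=\overline{\nabla_2g}+O(\alpha-2),\\
\xi'&=\overline{v_2}-\overline{f_2}+O(\alpha-2).
\end{align*}
These combine to
\[
\overline{v_2}\,'+\overline{v_2}=\overline{\nabla_2g}-\fs\overline{f_2}+O(\alpha-2)=O(\alpha-3/8).
\]
So $\overline{v_2}=O_\infty(\alpha-3/8)$. By Lemma \ref{Lnorm}(d) and \eqref{rule}, $v_2-\overline{v_2}=O_\infty(\alpha-1)$. The definition of $\bf h$ then gives the bound for $\Xi'$, and \eqref{C1} is proved.

{\bf 3.} \emph{The deformation.} By \eqref{C1} and \eqref{I3}, $\Xi$ and $\nabla_1\Xi$ are $O(\alpha_1)$. Since $\nabla_2\Xi-\overline{\nabla_2\Xi}=O(\alpha-2)$, it remains to estimate two averages.

The average $\overline{\nabla_2\Xi_2}$ is the relative change of thickness, and it is controlled by conservation of mass. The hypothesis on $f$ gives
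\[
(\nabla\cdot\Xi+\e d_0\Psi_s-f_0)'=\nabla\cdot({\bf h}-\mathcal K\Xi).
\]
The function $\nabla\cdot\mathcal K\Xi$ is odd in $y_2$, and $\overline{\nabla_2h_2}=0$. Hence, with $Y=\int_{1/2}^\tau(h_1/a)\,d\tau$, the average of
\[
\nabla\cdot\Xi+\e d_0\Psi_s-f_0-\partial_1Y
\]
is independent of $\tau$. Since the weights decrease with $\tau$, this average is $O(0)$. By \eqref{I3}, $\partial_1Y=O(\alpha_1)$. Thus $\overline{\nabla_2\Xi_2}=O(\alpha_1)$.

For $\vartheta=\overline{\nabla_2\Xi_1}$, the identity $\overline{\nabla_2h_1}=0$ reads
\[
\vartheta'+\Big(\fs-\frac{a'}a+3\varsigma\Big)\vartheta=\overline{\nabla_1v_2}-\fs\overline{\nabla_1\Xi_2}-\overline{\nabla_2f_1}.
\]
The coefficient of $\vartheta$ differs from $1$ by at most $C\ell^2/t$. Therefore $\vartheta'+\vartheta=\overline{\partial_1(v_2/a)}+O(\alpha_1)$. Let $Y'+Y=v_2/a$, with $Y=0$ at $\tau=1/2$. Then $\partial_1Y=O(\alpha-1/4)$ by \eqref{I2}, and $\vartheta-\overline{\partial_1Y}=O(\alpha_1)$ by \eqref{I1}. We conclude that $\nabla\Xi=O(\alpha_1)$. Also $\nabla\Psi={\bf v}-\mathbb S\Xi=O(\alpha_1)$.

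{\bf 4.} \emph{Second derivatives.} Let $\Upsilon=\Psi+w_0\cdot\Xi$. For $s\ge6\ell$, \eqref{back} gives
\[
\Upsilon'=G:=g-\Upsilon+w_0\cdot\Xi'\ \text{ on }\partial\mathcal C,\qquad \nabla\Upsilon={\bf v}+(\nabla\Xi)^Tw_0 .
\]
Since $|w_0|\lesssim t^{-1}$ and $\nabla w_0=\mathbb S$, both $\nabla\Upsilon$ and $\nabla G$ are $O(\alpha-3/8)$. Estimate \eqref{B3} involves only boundary values, so it gives $\nabla^2E\Upsilon=O(\alpha-1/4)$. By Step 3 and \eqref{Ha}, $\nabla^2(w_0\cdot\Xi)=O(\alpha_1)$. Hence $\nabla^2E\Psi=O(\alpha_1)$, and \eqref{B1} gives $\bD^2\Psi=O(\alpha_1)$.

By \eqref{K}, the boundary datum of $\Xi'$ and its $\bD$-derivative are now $O(\alpha_1)$. So \eqref{B1} gives $\bD\Xi'=O(\alpha_1)$, and \eqref{B1} and \eqref{B3} give $\nabla^2\Xi=O(\alpha_1+1/8)$. This proves the Claim.
\end{proof}

\subsection{The nonlinear problem}
\begin{problem}\label{P3}
Given $\lambda$ and a pair $V$ on $\{|s-\ell|\le3\}$, find $W$ on $\mathcal C$ that vanishes on $\partial\mathcal C\cap\{s\le\ell\}$, satisfies \eqref{phys}--\eqref{gauge} for $s\ge\ell+2$, and satisfies
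\begin{equation}\label{eqW}
\mathcal L_0W=\zeta_1\mathcal Q\big(W+(1-\zeta_1)V,\lambda\big)+[\mathcal L_0,\zeta_1]V\qquad\text{for }s\le3\ell .
\end{equation}
\end{problem}

\begin{proposition}\label{Pfar}
If $|\lambda|+\|V\|_\sharp\le\e^{1.1}$, then Problem \ref{P3} has a solution with
\[
\|W\|_{\rm II}+\e^{-1.02}[W]_{\rm I}\preceq\e^{-1}\|V\|_\sharp+\e,
\]
where $[W]_{\rm I}$ is taken over $\{2\ell\le s\le2\ell+3\}$. In the norm on the left, $W$ is a Lipschitz function of $(V,\lambda)$ with constant $\preceq\e^{-1}$.
\end{proposition}

\begin{proof}
{\bf 1.} By Lemma \ref{Lnorm}(a), $\mathcal G$ is a Banach algebra and $\mathcal V\subset\mathcal G$ is a module over it. For a product of two elements of $\mathcal V$, the norm required of $g$ in $\mathfrak d$ is bounded by the product of their norms. The background satisfies $X_0\in\mathcal G$ and $w_0,\ \fg N,\ \fg(|y|^2-1)\in\mathcal V$.

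Let $\|W\|_{\rm II}\le\delta$ with $\delta$ small. Then $\|F-I\|_{\mathcal G}+\|w-w_0\|_{\mathcal V}\lesssim\delta$, and $\|\e\varpi-\Psi_s\|_{\mathcal V}\lesssim\e$ by \eqref{varpi}. Since $\varrho$ is analytic and $|\lambda|\le\e$,
\[
\|\hat\rho-1\|_{\mathcal G}\lesssim\e,\qquad \|\e^{-1}(\mu-1)-d_0\Psi_s\|_{\mathcal G}\lesssim\e .
\]
It follows from \eqref{nonlin} that $\bf f$, $g$ and $f_0$ are $O(\delta^2+\e)$ in the norms occurring in $\mathfrak d$.

The same bound holds for $\|f_0'\|_0$. For the first term of $f_0$, use $(\nabla\Xi)'=\nabla\Xi'-(\nabla\Xi)\mathbb S$. The other two terms are $\e$ times elements of $\mathcal G$ of norm $O(\delta^2+\e)$, and $\e\partial_\tau=\partial_s$.

Evaluating the linear terms at $\tilde\tau$ instead of $\tau$ produces errors of relative size $O(\e\ell)$, supported in $s\le6\ell$. Altogether, the nonlinear terms have $\mathfrak d\lesssim\delta^2+\e\ell$. By the same estimates, they are Lipschitz in $W$ with constant $\lesssim\delta+\e\ell$, and in $\lambda$ with constant $\lesssim1$.

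{\bf 2.} Write $V=(\psi^V,\Xi^V)$. On the support of $\zeta_1$, the function $(1-\zeta_1)V$ agrees with a function of $\|\cdot\|_{\rm II}$-norm $\lesssim\e^{-1}\|V\|_\sharp$. The commutator in \eqref{eqW} contributes $O(\e^{-1}\|V\|_\sharp)$ to $\mathfrak d$, except for the term $\e^{-2}\psi^V\partial_s\zeta_1$ in the condition for $\Psi'$. We remove this term by subtracting
\[
\Psi^\flat=\e^{-1}\big(1-\chi(4\tau/\tau_0)\big)\int_{-\infty}^s\psi^V\partial_s\zeta_1\,ds
\]
from $\Psi$. This function is supported where $\fr=0$. Both its $\|\cdot\|_{\rm II}$-norm and the data that it leaves are $O(\e^{-1}\|V\|_\sharp)$. Proposition \ref{Plin} and the contraction principle now give the solution and the assertions about $\|\cdot\|_{\rm II}$.

{\bf 3.} For $2\ell\le s\le2\ell+3$ we have $\sigma<\sigma_*/5<\sigma_1$. So on this set $\|\cdot\|_0$ controls the unweighted norm $[\cdot]$, even with an additional $\theta$-derivative. In this norm, $\psi=\e\Psi$ and its first two derivatives are $O(\e\|W\|_{\rm II})$, and so are $\Xi_s=\e\Xi'$ and its first derivatives.

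To bound $\Xi$ and its $y$-derivatives, apply \eqref{slice} with $\Delta_y\Xi=-\Xi_{ss}$ and $u^\circ=\int_\ell^s\Xi_s\,ds$. This gives $O(\e\ell\|W\|_{\rm II})$. The weight contributes $e^{-2\beta\ell}=\e^{0.02}$. The same argument applies to differences.
\end{proof}

\section{Free boundary problem for the infinitely long jet}\label{s6}
\subsection{Proof of Theorem \ref{T2}}
We alternate between the two problems, in the manner of Schwarz. Start from $W$ on $\{2\ell\le s\le2\ell+3\}$ with $[W]_{\rm I}\le\e^{6/5}$. Proposition \ref{Pnear} gives $(V,\lambda)$ with $|\lambda|+\|V\|_\sharp\preceq\e^{1.19}$. Proposition \ref{Pfar} then gives a new $W$ with
\[
\|W\|_{\rm II}\preceq\e^{0.19},\qquad [W]_{\rm I}\preceq\e^{1.21}.
\]
The composite map has Lipschitz constant $\preceq\e^{0.01}$. For large $L$ it therefore has a fixed point, for which \eqref{eqV} and \eqref{eqW} both hold.

We must show that $V$ and $W$ describe the same flow. Put
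\[
U=W+(1-\zeta_1)V,\qquad Z=\zeta_1V-\zeta_2W .
\]
Then $V+(1-\zeta_2)W=U+Z$. The commutators in \eqref{eqV} and \eqref{eqW} cancel, and we obtain
\[
\mathcal L_0Z=\zeta_1\zeta_2\big(\mathcal Q(U+Z,\lambda)-\mathcal Q(U,\lambda)\big)\ \text{ in }\mathcal C,\qquad Z=0\ \text{ on }\Gamma^-.
\]
Use the norms of Section \ref{s4} with $\sigma_*/2$ in place of $\sigma_*$. On the support of $\zeta_1\zeta_2$, the radius is then below $\sigma_*/5$. So the unweighted norms of $U$ and $Z$ there are finite and $\preceq\e^{0.19}$. Also $e^{-\beta|s|}Z_s\in H^1(\mathcal C)$.

Apply Lemma \ref{Lnear}(ii), first to the $\psi$-component of $Z$ and then to the $\Xi$-component. By Step 1 of the proof of Proposition \ref{Pnear}, we get $[Z]_{\rm I}\preceq\e^{0.19}[Z]_{\rm I}$. Hence $Z=0$.

It follows that $U=V$ for $s\le2\ell$, while $U=W$ for $s\ge\ell+2$. So $(U,\lambda)$ solves \eqref{phys}--\eqref{gauge} everywhere. Estimate \eqref{est1} follows from Proposition \ref{Pnear}, and \eqref{est2} follows from the bound on $\|W\|_{\rm II}$. \qed

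\subsection{Proof of Theorem \ref{T1}(b)}
The set $tX_0(\DD)$ is the ellipse with semi-axes $\mathcal A(t)$ and $1/\mathcal A(t)$. The map $tX_0\mapsto tX$ has differential $F=I+O(\e^{1/6})$ on this convex set. The map $tX\mapsto{\bf X}^{\rm far}$ changes distances by a factor $1+O(\e^2)$. This proves the statement about the sections.

By \eqref{est2} and \eqref{varpi}, $|\e\varpi|+|w|\lesssim t^{-1/4}$. The radial and angular components of ${\bf u}/(1+\lambda)$ are $1+\e^2\varpi$ and $\e\mathfrak nw$, so the estimate for $\bf u$ follows. Bernoulli's law gives the estimate for $p$.

Finally, $\|X'\|_{\infty,-1/4}\lesssim1$ on $\tau\ge1$, where $\sigma_2\ge\bar\sigma$. Hence $X$ converges, as $\tau\to\infty$, to an analytic function on $\overline\DD$. Since $\partial_2X=O(t^{-2})$, the limit $X_\infty$ depends only on $y_1$, and $\partial_1X_\infty=(\sqrt2,0)+O(\e^{1/6})$. The rescaled sections converge to a rotation of the arc $\omega(\e X_\infty([-1,1]))$. \qed

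\subsection{Proof of Theorem \ref{T1}(c)}
We return to the coordinates of Section \ref{s2}. By \eqref{num}, we can fix $\kappa\in(\kappa_2/2,\kappa_1)$. Consider perturbations $\phi$ for which the $W^{1,7/2}$ norms of $e^{\kappa x_1^+}\nabla_{\bf x}\phi$ on unit slabs are square summable. The linearized conormal problem, with data in divergence form, is uniquely solvable in this class up to constants. This follows from the Lax--Milgram theorem, local estimates, and separation of variables in the pipe. We pull a deformed nozzle back to $\N$. The implicit function theorem then shows that the flow depends smoothly on the deformation, in this class.

Let $\mathfrak a(x_1)$ be the coefficient of $J_2(\mathfrak j_2r)e^{2i\theta}$ in $\varphi_\N$. In the straight part of the pipe, $\partial_{x_1}^2\mathfrak a-\kappa_2^2\mathfrak a=Q$, where $Q$ is at least quadratic in the derivatives of $\varphi_\N-x_1$. For any $x$ beyond the deformation,
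\begin{equation}\label{q2}
q_2=e^{\kappa_2x}\big(\mathfrak a-\kappa_2^{-1}\partial_{x_1}\mathfrak a\big)(x)-\kappa_2^{-1}\int_x^\infty e^{\kappa_2x_1}Q\,dx_1 .
\end{equation}
Since $2\kappa>\kappa_2$, the number $q_2$ depends smoothly on the deformation. This proves the first assertion.

Now deform the wall to $r=1+\delta\,h(x_1-x_0)\cos2\theta$, where $0\le h\in C_c^\infty(0,1)$ and $h\not\equiv0$. Let $\dot\varphi$ and $\dot q_2$ be the derivatives with respect to $\delta$ at $0$. The translates $\dot\varphi(\cdot+x_0{\bf e}_1)$ satisfy energy bounds, and weighted bounds on $x_1>0$, that are uniform in $x_0$. As $x_0\to\infty$, they converge locally, up to constants, to the decaying solution of
\[
\dv(\mathbb A_0\nabla_{\bf x}\phi)=0\ \text{ in }\mathcal C,\qquad \phi_r=\partial_{x_1}h\,\cos2\theta\ \text{ on }\partial\mathcal C .
\]
Differentiate \eqref{q2} with $x=x_0+2$, and multiply by $e^{-\kappa_2x_0}$. The integral term is $O(e^{-\kappa_1x_0})$, because $\kappa_1+\kappa>\kappa_2$. By separation of variables, the other term converges to a nonzero multiple of
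\[
\int e^{\kappa_2x_1}\partial_{x_1}h\,dx_1=-\kappa_2\int e^{\kappa_2x_1}h\,dx_1\ne0 .
\]
Hence $\dot q_2\ne0$ for a fixed large $x_0$. If $q_2=0$ at $\delta=0$, then $q_2\ne0$ for all small $\delta\ne0$. Moving the origin beyond the deformation multiplies $q_2$ by a positive number and restores the setting of Section \ref{s2}. \qed

\end{document}
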